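\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Sp}{\mathbb S}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathcal H}
\newcommand{\D}{\mathcal D}
\newcommand{\V}{\mathcal V}
\newcommand{\Z}{\mathcal Z}
\newcommand{\bT}{\mathbf T}
\newcommand{\bC}{\mathbf C}
\newcommand{\bU}{\mathbf U}
\newcommand{\bI}{\mathbf I}
\newcommand{\bV}{\mathbf V}
\newcommand{\bR}{\mathbf R}
\newcommand{\dd}{\mathrm d}
\newcommand{\db}{\bar\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\detH}{\det\nolimits_{\mathcal H}}
\newcommand{\dett}{\det\nolimits_3}

\begin{document}

\title[The Coulomb gas on the sphere]{The Coulomb gas on the sphere: analyticity and finite-size expansion near $\beta=2$}
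\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that the partition function of the two-dimensional Coulomb gas with $N$ particles on the sphere has no zeros in a complex disc around $\beta=2$ whose radius does not depend on $N$. In this disc we obtain a complete large $N$ expansion with holomorphic coefficients. Hence the free energy is analytic across $\beta=2$, and the universal term $-\frac16\log N$ predicted by Jancovici, Manificat and Pisani persists beyond $\beta=2$. We also get a Berry--Esseen theorem for the energy. We first represent the cumulant generating function of the energy, a bivariate linear statistic of a determinantal point process, through short-range kernels only. The main results then follow from a convergent expansion in connected graphs and the symmetry of the sphere.
\end{abstract}

\maketitle

\section{Introduction}

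The two-dimensional Coulomb gas, or one-component plasma, is a basic model of statistical mechanics which also appears in non-Hermitian random matrix theory and in the quantum Hall effect; see \cite{Le,Sf}. At the inverse temperature $\beta=2$ it is a determinantal point process and can be solved exactly. In this paper we consider the gas on the sphere and study two questions about the temperatures around this value. Is the free energy analytic there? And is the logarithmic finite-size correction independent of the temperature, as physicists have predicted?

Let $\Sp\subset\mathbb R^3$ be the sphere of radius $\sqrt N/2$, whose area is $\pi N$. We write $da$ for the area element, $\dd(a,b)$ for the Euclidean distance in $\mathbb R^3$, and $G(a,b)=-\log\dd(a,b)$. The energy of $N$ unit charges in a uniform neutralizing background is
\begin{equation}\label{energy}
H_N=\frac12\iint_{a\ne b}G\,d\nu\,d\nu=\sum_{i<j}G(a_i,a_j)+\frac{N^2}4(\log N-1),
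\end{equation}
where $\nu=\sum_i\delta_{a_i}-da/\pi$. For $\operatorname{Re}\beta>0$ the partition function is
\[
Z_N(\beta)=\frac1{N!}\int_{\Sp^N}e^{-\beta H_N}\,da_1\cdots da_N .
\]
Whenever $Z_N(\beta)\neq0$, we denote by $\E_\beta$ the integral against the normalized, possibly complex, measure proportional to $e^{-\beta H_N}$. The case $\beta=2$ is the spherical ensemble \cite{Ca}.

We first show that the zeros of $Z_N$ stay away from $\beta=2$.

\begin{thm}\label{zero}
There are constants $\ep,C>0$ such that, for all $N\ge1$ and all $\beta\in\C$ with $|\beta-2|<\ep$,
\[
Z_N(\beta)\ne0\qquad\text{and}\qquad|\partial_\beta\log Z_N(\beta)|\le CN .
\]
\end{thm}

We take the branch of $\log Z_N$ which is real at $\beta=2$. Our main result is its complete expansion.

\begin{thm}\label{expansion}
There are $\ep>0$ and holomorphic functions $p,c_0,c_1,\dots$ on the disc $|\beta-2|<\ep$ such that, for every $K\ge1$ and uniformly in this disc,
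\begin{equation}\label{main}
\log Z_N(\beta)=Np(\beta)-\frac16\log N+\sum_{k=0}^{K-1}\frac{c_k(\beta)}{N^k}+O_K(N^{-K}).
\end{equation}
\end{thm}

The free energy per particle is $-p(\beta)/\beta$. Let $Q_m$ denote the $m$-th cumulant. Differentiating \eqref{main} at $\beta=2$ gives the following corollary.

\begin{cor}\label{series}
The free energy is analytic at $\beta=2$, and the perturbation series around the determinantal point converges to it. That is, the limits $q_m=\lim_NQ_m(H_N)/N$ exist for the spherical ensemble, and
\[
p(\beta)=\frac12\log(2\pi^3)+\sum_{m\ge1}\frac{q_m}{m!}(2-\beta)^m,\qquad|\beta-2|<\ep .
\]
\end{cor}

The next theorem describes the fluctuations of the energy on both sides of $\beta=2$.

\begin{thm}\label{clt}
There are $\ep',C>0$ such that the following hold under $\E_\beta$, for real $\beta$ with $|\beta-2|<\ep'$ and $N\ge2$. For each $m\ge1$,
\[
|Q_m(H_N)|\le C^mm!\,N,\qquad(-1)^mQ_m(H_N)=Np^{(m)}(\beta)+c_0^{(m)}(\beta)+O_m(N^{-1}).
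\]
In addition $p''(\beta)>0$, and the Kolmogorov distance between the law of $(H_N-\E_\beta H_N)/\sqrt{\Var H_N}$ and the standard Gaussian law is at most $CN^{-1/2}$.
\end{thm}

There is a large literature on the partition function. In the plane, the thermodynamic limit goes back to Sari and Merlini \cite{SM}, and expansions up to the term of order $N$ hold for all $\beta>0$ \cite{LS,BBNY,AS}. These results do not exclude a singularity of the free energy at any given temperature. Jancovici \cite{Ja} proposed the expansion in powers of $\beta-2$ and computed the specific heat at $\beta=2$. Jancovici, Manificat and Pisani \cite{JMP} predicted that on a surface of Euler characteristic $\chi$, $\log Z_N$ contains the term $-\frac\chi{12}\log N$ throughout the fluid phase; see also \cite{ZW}. This has been verified at $\beta=2$ in many geometries, e.g., \cite{JMP,BKS,Bo}, and tested on small systems at $\beta=4,6$ \cite{TF}.

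Two recent papers are the closest to ours. Boursier and Lebl\'e \cite{BL} proved that the correlations of the planar gas decay exponentially for $\beta\le2$, and that its Gibbs state is then unique among processes with controlled fluctuations. Wu \cite{Wu} proved the central limit theorem for the energy at $\beta=2$ on compact Riemann surfaces, with the variance determined up to $O(\log^2N)$. For the energy of one-dimensional log-gases see \cite{BMSS}, and for analyticity in a lattice Coulomb gas see \cite{DL}. To our knowledge, Theorems \ref{zero} and \ref{expansion} give the first proof that the free energy is analytic across $\beta=2$, and the first proof of the prediction of \cite{JMP} at temperatures $\beta>2$. Our $\ep$ is small and not explicit, and we do not treat the planar droplet, which has an edge.

At $\beta=2$ the energy is a multivariate linear statistic of a determinantal point process, as studied by Feng, G\"otze and Yao \cite{FGY}. They write the cumulants of such a statistic as sums over connected graphs, in which the points are tied together by the test function and by cycles of kernels. Since $Z_N(2-s)=Z_N(2)\,\E_2e^{sH_N}$, our problem is comparable to summing such an expansion to all orders for the test function $G$. There are two obstacles: $G$ does not decay, and there are too many graphs to bound one at a time. We remove the first by writing the long-range part of $G$ as the covariance of a Gaussian field $f$. An exact identity (Lemma \ref{block}) shows that, up to a factor which can be divided out, the kernel cycles depend on $f$ only through $\db f$, and this field has a finite range of dependence. We remove the second by keeping the cycles summed in determinants and imposing connectedness only on unit cells of the sphere.

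Several of the tools are classical. The Gaussian representation is the one used for Debye screening at high temperature in \cite{BF,Im}. Lemma \ref{chiral} is a form of Quillen's anomaly formula \cite{Qu}; see \cite{KMMW} for its use at $\beta=2$. Lemma \ref{detbound} is modeled on Seiler's bound for the Yukawa determinant \cite{Se}, and the decoupling parameters come from constructive field theory \cite{GJS}.

\medskip
\emph{Notation.} The constants $C,c>0$ are absolute and may change from line to line, while $C_R$ may also depend on $R$. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_p$ for the norm of the Schatten class $\mathfrak S_p$. For $X\in\mathfrak S_3$, $\dett(1-X)=\prod_j(1-\lambda_j)e^{\lambda_j+\lambda_j^2/2}$, where the $\lambda_j$ are the eigenvalues of $X$; see \cite[Chapter 9]{Si}. We assume that $N$ exceeds a large absolute constant. The finitely many other values are covered by decreasing $\ep$.

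\section{A graphical representation of the partition function}

\subsection{Cells and kernels}
Put $\eta=1/N$ and $\theta(z)=1+\eta|z|^2$. The \emph{north chart} is the stereographic coordinate $z$ which vanishes at the north pole and satisfies
\[
da=\theta(z)^{-2}d^2z,\qquad\dd(z,z')=|z-z'|\,\theta(z)^{-1/2}\theta(z')^{-1/2}.
\]
The \emph{south chart} is $N/z$, and the same formulas hold in it. We cut each hemisphere, in its own chart, by the unit squares centered at the Gaussian integers. The pieces are the \emph{cells} $\square_x$. Each cell $x$ comes with its chart, the center $z_x$ of its square, and the disc $B_x=\{|z-z_x|<10\}$. We write $1_x$ for the indicator of $\square_x$, and $\dd(x,y)$ for the distance between the centers.

Two cells are \emph{adjacent} if their discs of radius $20$ intersect. This defines a graph of bounded degree. If $x,y$ are not adjacent, then $\dd(B_x,B_y)>5$. For each pair $x,y$ we fix a connected set $[x,y]$ which contains $x,y$ and has at most $C(1+\dd(x,y))$ cells, with $[x,x]=\{x\}$. If both cells lie in $|z|\le\sqrt N/2$, we take the lattice path which goes first horizontally and then vertically.

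Let $\mathcal L^0$ be the space of $L^2$ sections of $\mathcal O(N-1)$ with the Fubini--Study metric, and let $\mathcal L^1$ be the space of $L^2$ forms of type $(0,1)$ with values in this bundle. In either chart we identify both spaces with $L^2(d^2z)$, sending a section $U$ to $U\theta^{-(N+1)/2}$ and a form $U\,d\bar z$ to $U\theta^{-(N-1)/2}$. On $B_x$ we always use the chart of $x$. Let $D$ be the $\db$ operator from sections to forms. Its kernel $\HH$ corresponds to the polynomials $U$ of degree less than $N$. The orthogonal projection $P$ onto $\HH$, and an operator $S:\mathcal L^1\to\mathcal L^0$, are given by
\begin{equation}\label{kernels}
P(z,z')=\frac{(1+\eta z\bar z')^{N-1}}{\pi\,(\theta(z)\theta(z'))^{(N+1)/2}},\qquad S(z,z')=\frac{1+\eta z\bar z'}{z-z'}\,P(z,z').
\end{equation}
The Cauchy--Pompeiu formula and the identity $\partial_{\bar z'}[(1+\eta z\bar z')/\theta(z')]=\eta(z-z')/\theta(z')^2$ give
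\begin{equation}\label{DS}
DS=1,\qquad SD=1-P,\qquad PS=0 .
\end{equation}
By ellipticity $S$ maps $L^2$ to $H^1$, so $S\in\mathfrak S_p$ for all $p>2$. The spherical ensemble is the determinantal point process with kernel $P$, and $\E_2\prod_im(a_i)=\detH(PmP)$ for bounded functions $m$.

\subsection{Splitting of the energy}
Fix a smooth radial probability density $\chi_0$ supported in $|z|\le1/4$. Let $\chi^{\rm n}_a$ and $\chi^{\rm s}_a$ be its translates to the point $a$ in the north and south charts, viewed as measures on $\Sp$. Put $\chi_a=\vartheta(a)\chi_a^{\rm n}+(1-\vartheta(a))\chi_a^{\rm s}$. Here $\vartheta$ is a fixed smooth function of $\eta|z|^2$ with values in $[0,1]$, equal to $1$ for $|z|\le\sqrt N$ and to $0$ for $|z|\ge2\sqrt N$.

In each chart, $G(\cdot,b)-\frac12\log\theta$ is harmonic away from $b$. Hence there is a smooth function $k$ such that $\int G(\cdot,b)\,d\chi_a=G(a,b)+k(a)$ whenever $\dd(a,b)>1/4$. We define
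\[
G_0(a,b)=\iint G\,d\chi_a\,d\chi_b-k(a)-k(b),\qquad w=G-G_0 .
\]
Then $w=0$ for $\dd(a,b)>1/2$. The kernel $G_0$ is smooth, and on $B_x\times B_x$ each of its derivatives is bounded uniformly in $x$ and $N$. In particular,
\[
|w|\le Cw_*,\qquad\text{where}\quad w_*(a,b):=\max\{0,\log(4/\dd(a,b))\}.
\]
By \eqref{energy},
\begin{equation}\label{split}
H_N=\frac12\iint G_0\,d\nu\,d\nu+\sum_{i<j}w(a_i,a_j)+\sum_iu(a_i)+b_N,
\end{equation}
where $b_N$ is a constant and $u(a)=-\frac12G_0(a,a)-\frac1\pi\int w(a,b)\,db$ satisfies $|u|\le C$.

The kernel $G$, and hence $G_0$, is positive semidefinite on measures of total mass zero. So there is a smooth centered real Gaussian field $\phi$ with $\int\phi\,da=0$ such that $\int\phi\,d\nu$ has variance $\iint G_0\,d\nu\,d\nu$ for every such measure $\nu$. Let $\psi$ be an independent copy of $\phi$, let $f=(\phi+i\psi)/2$, and write $\mathbf E$ for the expectation over $f$. For $t\in\C$ and $s=t^2$,
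\begin{equation}\label{HS}
\exp\Big(\frac s2\iint G_0\,d\nu\,d\nu\Big)=\mathbf E\prod_ie^{t\phi(a_i)} .
\end{equation}

\subsection{Summation of the kernel cycles}
In the rest of this section $f=(\phi+i\psi)/2$ is any fixed smooth function with $\int f\,da=0$. Let $\xi=[D,f]:\mathcal L^0\to\mathcal L^1$, which in a chart is the multiplication by $\theta\,\db f$. Let $\V(f,g)=\tr(Pf(1-P)g)$ be the bilinear covariance form of linear statistics. Since $(1-P)fP=S\xi P$,
\begin{equation}\label{q}
q:=\V(f,\bar f)=\tr(S\xi P\xi^*S^*),\qquad\V(f,f)+\V(\bar f,\bar f)+\V(\psi,\psi)=2q .
\end{equation}
Also $\V(\phi,\phi)+\V(\psi,\psi)=4q$, so $0\le\V(\psi,\psi)\le4q$. Put $L_t=1-tS\xi$.

\begin{lem}\label{chiral}
For all $t\in\C$, we have $\detH(Pe^{tf}P)=e^{t^2\V(f,f)/2}\dett L_t$.
\end{lem}

\begin{proof}
By \eqref{DS}, on smooth sections,
\begin{equation}\label{intertwine}
L_te^{tf}=Pe^{tf}+Se^{tf}D .
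\end{equation}
This operator is triangular with respect to $\HH\oplus\HH^\perp$, and its diagonal entries are $Pe^{tf}P$ and $Se^{tf}D$. The second entry is bounded and entire in $t$ by \eqref{intertwine}, and it is invertible on $\HH^\perp$ with inverse $Se^{-tf}D$. So $L_t$ and $Pe^{tf}P\oplus1$ differ by invertible entire factors. Such factors preserve the algebraic multiplicity of a point of non-invertibility \cite{GS}. Hence $\dett L_t$ and $\detH(Pe^{tf}P)$ have the same zeros with the same multiplicities.

Both functions are entire of order at most $5/2$, because $S\xi\in\mathfrak S_{5/2}$. By Hadamard's theorem their ratio is the exponential of a polynomial of degree at most $2$. To identify it, note that $\log\dett L_t=O(t^3)$, while $\log\detH(Pe^{tf}P)=\frac t\pi\int f\,da+\frac{t^2}2\V(f,f)+O(t^3)$.
\end{proof}

For $\bT\in\mathfrak S_3$ and $\bC\in\mathfrak S_1$ we define
\[
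\D(\bT,\bC)=\dett(1-\bT+\bC)\exp\tr(\bC+\bT\bC-\bC^2/2).
\]
This function is entire on $\mathfrak S_3\times\mathfrak S_1$, invariant under similarity, and multiplicative over direct sums. If $\bT\in\mathfrak S_1$, it equals $\det(1-\bT+\bC)\exp\tr(\bT+\bT^2/2)$. By continuity we get
\begin{align}
\D(\bT,\bC)&=\dett(1-\bT)\det\big(1+\bC(1-\bT)^{-1}\big)&&\text{if $1-\bT$ is invertible},\label{D1}\\
\D(\bU+\bI,\bC)&=\D(\bU,\bC-\bI)\exp\tr(\bI+\bU\bI+\bI^2/2)&&\text{if $\bI\in\mathfrak S_1$}.\label{D2}
\end{align}
Given a finite rank operator $J$ on $\mathcal L^0$, we consider on $\mathcal L^0\oplus\mathcal L^1$ the operators
\begin{equation}\label{TC}
\bT=\begin{pmatrix}tS\xi&0\\-S^*&tS^*\xi^*\end{pmatrix},\qquad
\bC=\begin{pmatrix}PJ&-tP\xi^*\\S^*J&0\end{pmatrix}.
\end{equation}

\begin{lem}\label{block}
For all $t\in\C$,
\[
e^{t^2\V(\psi,\psi)/2}\detH\big(Pe^{t\bar f}(1+J)e^{tf}P\big)=e^{t^2q}\,\D(\bT,\bC).
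\]
\end{lem}

\begin{proof}
Both sides are entire, so we may take $t$ small. Put $L'_t=1-t\xi^*S^*=L_{\bar t}^*$. By \eqref{intertwine} and its adjoint, $e^{tf}P=L_t^{-1}Pe^{tf}P$ and $Pe^{t\bar f}=Pe^{t\bar f}PL_t'^{-1}$. By Lemma \ref{chiral}, its complex conjugate and \eqref{q}, the left side of the claim equals
\[
e^{t^2q}\,\dett L_t\,\dett L_t'\,\detH\big(PL_t'^{-1}(1+J)L_t^{-1}P\big).
\]
The product of the two regularized determinants is $\dett(1-\bT)$.

Since $PL_t=P$ and $t\xi^*(1-tS^*\xi^*)^{-1}S^*=L_t'^{-1}-1$, the Schur complement of the lower right entry of $1-\bT+\bC$ is
\[
\Sigma=L_t+PJ+P(L_t'^{-1}-1)(1+J)=(1-P)L_t+PL_t'^{-1}(1+J).
\]
Therefore
\[
\det\big(1+\bC(1-\bT)^{-1}\big)=\det(\Sigma L_t^{-1})=\detH\big(PL_t'^{-1}(1+J)L_t^{-1}P\big),
\]
and the lemma follows from \eqref{D1}.
\end{proof}

\subsection{The short-range graphs}
Let $h$ be a bounded function and let $v$ be a symmetric function of two points with $|v|\le w_*$. For a finite set $A\subset\Sp$ we put
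\begin{align*}
W(A)&=\prod_{a\in A}(1+h(a))\prod_{\{a,b\}\subset A}e^{v(a,b)},\\
F(A)&=\sum_{\mathfrak g}\prod_{\{a,b\}\in\mathfrak g}(e^{v(a,b)}-1)\prod_{a\text{ isolated}}h(a)\prod_{a\text{ not isolated}}(1+h(a)),
\end{align*}
where $\mathfrak g$ runs over the simple graphs with vertex set $A$. Expanding the products gives $W(A)=\sum_{A'\subset A}F(A')$. Moreover $F(A\cup A')=F(A)F(A')$ if $\dd(A,A')>4$. We write $A_x=A\cap\square_x$ and $n_x=|A_x|$. The symbol $\int dA$ means the sum over $(n_x)$ of the integrals against $\prod_x(n_x!)^{-1}\prod_{a\in A}d^2z_a$.

On $B_x$ we define
\[
f_x(z)=\frac1\pi\int_{B_x}\frac{\db f(z')}{z-z'}\,d^2z',\qquad\gamma_x=e^{tf_x}P(\cdot,z_x),\qquad\gamma'_x=e^{t\bar f_x}P(z_x,\cdot).
\]
The functions $\varphi_{x,j}=\sqrt{(j+1)/\pi}\;10^{-j-1}(z-z_x)^j1_{B_x}$, $j\ge0$, form an orthonormal basis of the Bergman space of $B_x$. Let $\mathbf i$ assign to each cell a sequence $0\le i_{x,1}<\dots<i_{x,n_x}$, and let $\mathbf j$ be another such assignment. We put
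\begin{align}
\Theta&=\prod_x\Big(\det[\varphi_{x,i_{x,l}}(a)]\;\overline{\det[\varphi_{x,j_{x,l}}(a)]}\prod_{a\in A_x}\gamma_x(a)\gamma'_x(a)\Big),\notag\\
J&=\sum_x\sum_{l=1}^{n_x}\tau_{x,l}\,(\gamma'_x)^{-1}|\varphi_{x,j_{x,l}}\rangle\langle\varphi_{x,i_{x,l}}|\,\gamma_x^{-1},\label{J}
\end{align}
where the determinants are indexed by $a\in A_x$ and $l\le n_x$. We denote by $[\tau]$ the extraction of the coefficient of $\prod_{x,l}\tau_{x,l}$.

\begin{lem}\label{rep}
With $J$ given by \eqref{J}, for all $t\in\C$,
\begin{equation}\label{eq:rep}
e^{t^2\V(\psi,\psi)/2}\,\E_2\Big[W(\{a_i\})\prod_ie^{t\phi(a_i)}\Big]=e^{t^2q}\int dA\,F(A)\sum_{\mathbf i,\mathbf j}\Theta\;[\tau]\D(\bT,\bC).
\end{equation}
\end{lem}

\begin{proof}
By continuity we may assume that $Pe^{t\phi}P$ is invertible on $\HH$. The ensemble weighted by $\prod_ie^{t\phi(a_i)}$ is biorthogonal, with kernel $K_t=e^{tf}P(Pe^{t\phi}P)^{-1}Pe^{t\bar f}$. So the expectation in \eqref{eq:rep} is
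\[
\detH(Pe^{t\phi}P)\int dA\,F(A)\det[K_t(a,b)]_{a,b\in A}.
\]
Since $f-f_x$ is holomorphic on $B_x$, the function $K_t(z,z')/(\gamma_x(z)\gamma'_y(z'))$ is holomorphic in $z\in B_x$ and antiholomorphic in $z'\in B_y$. Its coefficients in the basis $\varphi_{x,i}\overline{\varphi_{y,j}}$ are
\[
k_{(x,i),(y,j)}=\langle\varphi_{x,i},\gamma_x^{-1}K_t(\gamma_y')^{-1}\varphi_{y,j}\rangle .
\]
The Cauchy--Binet formula gives $\det[K_t(a,b)]=\sum_{\mathbf i,\mathbf j}\Theta\det k_{\mathbf i,\mathbf j}$, and this minor of $k$ equals $[\tau]\det(1+K_tJ)$. Finally,
\[
\detH(Pe^{t\phi}P)\det(1+K_tJ)=\detH\big(Pe^{t\bar f}(1+J)e^{tf}P\big),
\]
so Lemma \ref{block} applies.
\end{proof}

The right side of \eqref{eq:rep} involves $f$ only through $\db f$, and every kernel in it has short range.

\section{Properties of the kernels}

\subsection{Preliminaries}\label{prelim}
Let $\mathcal C_x$ be the operator on $L^2(\square_x)$ with kernel $1/(\pi(z-z'))$. We will use the following properties.
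\begin{itemize}
\item[(K1)] $|P(z,z_x)|^{\pm1}\le C$ and $|P(z_x,z)|^{\pm1}\le C$ for $z\in B_x$.
\item[(K2)] $\|1_xP1_y\|_1\le Ce^{-c\,\dd(x,y)^2}$.
\item[(K3)] For $x\ne y$, $\|1_xS1_y\|_2+\|1_xS^*1_y\|_2\le Ce^{-c\,\dd(x,y)^2}$.
\item[(K4)] $1_xS1_x=\alpha\,\mathcal C_x\,\alpha'+E$, where $\alpha,\alpha'$ are functions bounded by $C$ and $\|E\|_1\le C$. The operator $1_xS^*1_x$ is the adjoint of an operator of this form.
\end{itemize}
To check them, we read from \eqref{kernels} that
\[
\pi\theta(z)\theta(z')|P|=(1-\dd^2/N)^{(N-1)/2},\qquad\pi\theta(z)\theta(z')|S|=\dd^{-1}(1-\dd^2/N)^{N/2},
\]
where $\dd=\dd(z,z')$. This gives (K1). It also gives (K3): for $a\in\square_x$, the integral of $\dd(a,\cdot)^{-2}$ over $\square_y$ is at most $C\log(C/\dd(a,\partial\square_x))$, and $\partial\square_x$ consists of boundedly many segments and arcs.

Next, suppose that a kernel is holomorphic in $z\in B_x$ and bounded by $M$ on $B_x\times\square_y$. Its Taylor series at $z_x$ writes its restriction to $\square_x\times\square_y$ as a sum of rank one operators of norms at most $CM10^{-j}$, so its trace norm is at most $CM$. Applying this to $P(z,z')/P(z,z_x)$ gives (K2). For (K4), the function $(z-z')S(z,z')/P(z,z_x)$ is holomorphic and bounded in $z\in B_x$. We subtract its value at $z=z'$, divide by $z-z'$, and apply the same remark.

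We need two facts about $\mathcal C_x$. First, the Cauchy transform is bounded from $L^2$ to $H^1$ on a square, so the singular values of $\mathcal C_x$ satisfy $s_j\le Cj^{-1/2}$. Second,
\begin{equation}\label{volterra}
\alpha\,\mathcal C_x\,\alpha'\text{ has no nonzero eigenvalue if $\alpha,\alpha'$ are bounded.}
\end{equation}
Indeed, it suffices to show that $U=\mathcal C_x(mU)$ with $m$ bounded forces $U=0$. Extend $m$ by zero and extend $U$ to $\C$ by the Cauchy integral, so that $\db U=mU$. If $g$ is the Cauchy transform of $m$, then $Ue^{-g}$ is entire and tends to $0$ at infinity. Hence $U=0$.

We now turn to the Gaussian field. Put $M_x=\sup_{B_x}|\db f|$ and $m_x=|t|M_x$. By (K1),
\begin{equation}\label{gamma}
|\gamma_x|^{\pm1},\ |\gamma'_x|^{\pm1}\le Ce^{Cm_x}.
\end{equation}
The covariance of $\phi$ differs from $G_0$ by functions of one variable. Thus
\[
\mathbf E\,\db f(a)\,\db f(b)=0,\qquad\mathbf E\,\db f(a)\overline{\db f(b)}=\tfrac12\db_a\partial_bG_0(a,b).
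\]
The last expression vanishes for $\dd(a,b)>1/2$, since $\db_a\partial_bG=0$ off the diagonal. So the restrictions of $\db f$ to sets at distance greater than $1$ are independent.

The derivatives of this covariance are uniformly bounded, so by Sobolev's inequality $M_x$ has uniformly Gaussian tails. Color the cells with boundedly many colors so that adjacent cells have different colors. H\"older's inequality and independence then give $c_*>0$ such that, for every set $Y$ of cells,
\begin{equation}\label{gauss}
\mathbf E\exp\Big(c_*\sum_{x\in Y}M_x^2\Big)\le e^{|Y|}.
\end{equation}

\subsection{Determinant and integral estimates}\label{estimates}
Given complex numbers $\sigma=(\sigma_x)$ and an operator $O\in\{P,S,S^*\}$, we define
\[
O^\sigma=\sum_{x,y}\Big(\prod_{x'\in[x,y]}\sigma_{x'}\Big)1_xO1_y .
\]
Let $q^\sigma,\bT^\sigma,\bC^\sigma$ be given by \eqref{q} and \eqref{TC}, with $P,S,S^*$ replaced by $P^\sigma,S^\sigma,(S^*)^\sigma$. The first lemma is the key estimate. Its exponent is quadratic in the field, whereas the general bound for $\dett$ would give a cubic one, which is not integrable.

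\begin{lem}\label{detbound}
Let $R\ge2$. Suppose that $|\sigma_x|\le R$ for all $x$ and that $\sigma=0$ outside $Y$. Put $\mu^2=\sum_{x\in Y}m_x^2$. Then $|t^2q^\sigma|\le C_R\mu^2$, and for every finite rank operator $J$,
\[
|\D(\bT^\sigma,\bC^\sigma)|\le\exp\big(|Y|+C_R\mu^2+C_R\|J\|_1\big).
\]
\end{lem}

The next two lemmas control the points of $A$. Let $\Delta_x=\prod_{\{a,b\}\subset A_x}|z_a-z_b|/2$, so that $\Delta_x\le1$.

\begin{lem}\label{pauli}
We have $\sum_{\mathbf i,\mathbf j}|\Theta|\le\prod_xC^{n_x}e^{Cm_xn_x}4^{-n_x^2}\Delta_x^2$.
\end{lem}

\begin{lem}\label{singular}
There is an absolute constant $\kappa\in(0,1)$ such that, for fixed numbers $(n_x)$,
\[
\int\prod_{\{a,b\}\subset A}e^{\kappa w_*(a,b)}\prod_x\Delta_x\prod_{a\in A}d^2z_a\le\prod_x2^{n_x^2}.
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{detbound}]
The factor multiplying $1_xO1_y$ is at most $R^{C(1+\dd(x,y))}$, and it vanishes unless $x,y\in Y$. By (K2)--(K4) and Schur's test,
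\begin{gather*}
\|P^\sigma\|,\ \|S^\sigma\|,\ \|(S^*)^\sigma\|\le C_R,\qquad\|(S^*)^\sigma\|_3^3\le C_R|Y|,\\
\|tP^\sigma\xi^*\|_1\le C_R\sum_{x\in Y}m_x,\qquad\|t^2\xi P^\sigma\xi^*\|_1\le C_R\mu^2 .
\end{gather*}
This gives the bound on $q^\sigma$.

If $\|\bU\|\le1/2$, then $|\log\dett(1-\bU)|\le\|\bU\|_3^3$. Together with \eqref{D1}, \eqref{D2} and $|\det(1+X)|\le e^{\|X\|_1}$, this yields
\begin{equation}\label{basic}
\log|\D(\bU+\bI,\bC)|\le\|\bU\|_3^3+2\|\bC\|_1+4\|\bI\|_1+\tfrac12\operatorname{Re}\tr\bI^2 .
\end{equation}

We conjugate $\bT^\sigma$ and $\bC^\sigma$ by $\operatorname{diag}(1,\varkappa)$ and keep the same names. Choose $\varkappa>0$, depending only on $R$, so small that the lower left part $\mathbf N$ of $\bT^\sigma$ satisfies $\|\mathbf N\|\le1/8$ and $9\|\mathbf N\|_3^3\le|Y|/2$. Then
\[
2\|\bC^\sigma\|_1\le C_R\|J\|_1+C_R\sum_{x\in Y}m_x\le C_R\|J\|_1+\tfrac12|Y|+C_R\mu^2 .
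\]

Write $\bT^\sigma=\mathbf N+\bV+\bR$, where $\bV$ consists of the terms containing $\mathcal C_x$ or $\mathcal C_x^*$ in the two diagonal entries, as given by (K4). The operator $\bV$ is block diagonal with respect to the cells. Its block at $x$ has singular values $s_j\le C_Rm_xj^{-1/2}$, and $\bV$ has no nonzero eigenvalue by \eqref{volterra}. The remainder satisfies
\[
\|\bR\|_2^2\le C_R\mu^2,\qquad\|1_x\bR1_x\|_1\le C_Rm_x .
\]
So each of $\bV$ and $\bR$ has at most $C_R\mu^2\lambda^{-2}$ singular values larger than $\lambda$, for every $\lambda>0$. For $X\in\{\bV,\bR\}$, split the singular value decomposition at $1/8$ as $X=X^<+X^>$. Integrating the counting bound gives
\[
\|X^<\|\le1/8,\qquad\|X^<\|_3^3+\|X^>\|_1\le C_R\mu^2 .
\]
We apply \eqref{basic} with $\bU=\mathbf N+\bV^<+\bR^<$ and $\bI=\bV^>+\bR^>$. Then $\|\bU\|_3^3\le|Y|/2+C_R\mu^2$, and it remains to show that $|\tr\bI^2|\le C_R\mu^2$.

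First, $|\tr(\bR^>)^2|\le\|\bR\|_2^2$. Next, $\bV^>$ is block diagonal, so
\[
|\tr\bV^>\bR^>|\le|\tr\bV^>\bR|+|\tr\bV^>\bR^<|\le C_R\sum_{x\in Y}m_x^2+\|\bV^>\|_1 .
\]
For the last term we use \eqref{volterra}, which gives $\D(\lambda\bV,0)=\dett(1-\lambda\bV)=1$. For $|\lambda|=1$, the inequality \eqref{basic} applied to $\lambda\bV^<+\lambda\bV^>$ reads
\[
0\le C_R\mu^2+\tfrac12\operatorname{Re}\big(\lambda^2\tr(\bV^>)^2\big).
\]
Choosing the argument of $\lambda$, we get $|\tr(\bV^>)^2|\le C_R\mu^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{pauli}]
Fix a cell with $n$ points, and let $z_1,\dots,z_n$ be their coordinates relative to $z_x$, so that $|z_k|\le1$. The coefficient of $(z-z_x)^j$ in $\varphi_{x,j}$ is at most $9^{-j}$. The determinant $\det[z_k^{i_l}]$ is the Vandermonde determinant times a Schur polynomial $s_\lambda(z)$, where $\sum_li_l=|\lambda|+\binom n2$. Schur polynomials have nonnegative coefficients, and
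\[
\sum_\lambda s_\lambda(y)=\prod_k(1-y_k)^{-1}\prod_{k<l}(1-y_ky_l)^{-1}
\]
by \cite[I.5, Example 4]{Ma}. Taking all $y_k=1/9$, we obtain
\[
\sum_{i_1<\dots<i_n}|\det[\varphi_{x,i_l}(a)]|\le\Big(\frac98\Big)^n\Big(\frac9{80}\Big)^{\binom n2}\prod_{k<l}|z_k-z_l|\le2^n4^{-\binom n2}\Delta_x .
\]
The lemma follows by squaring and using \eqref{gamma}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{singular}]
We enlarge each cell to its full square, so the integral is an average. Within one cell, $\Delta_x\prod_{\{a,b\}\subset A_x}e^{w_*(a,b)}\le C^{n_x^2}$. Two distinct cells interact only if $\dd(x,y)\le6$, and each cell belongs to at most $k_0$ such pairs, with $k_0\ge1$ absolute. For such a pair put
\[
\Xi_{xy}=\Delta_x\Delta_y\prod_{a\in A_x,\,b\in A_y}e^{w_*(a,b)}.
\]
Assume $n_x\ge n_y$ and use the chart of $x$ for both cells, which changes distances by bounded factors. The Cauchy--Vandermonde identity gives
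\[
\Xi_{xy}\le C^{n_x^2}\,\Big|\det\Big[\big((z_a-z_b)^{-1}\big)_{b\in A_y}\ \Big|\ \big((z_a-z_x)^i\big)_{0\le i<n_x-n_y}\Big]_{a\in A_x}\Big|.
\]
In each of the $n_x!$ terms of the determinant, every $z_b$ occurs in exactly one factor. Hence the average of $\Xi_{xy}$ is at most $C^{n_x^2+n_y^2}$.

Let $2k_0\kappa\le1$. Since $\Delta_x\le1$, the integrand of the lemma is at most $\prod_xC^{\kappa n_x^2}\prod\Xi_{xy}^\kappa$. Split the interacting pairs into $2k_0$ families of disjoint pairs. By H\"older's inequality between the families, independence within each family and Jensen's inequality, the average is at most $\prod_xC^{\kappa n_x^2}$, with $C$ independent of $\kappa$. Now take $\kappa$ small.
\end{proof}

\section{Proof of Theorem \ref{zero}}

\subsection{The expansion in connected sets}
We call the parameters \emph{$\delta$-small} if $|t|\le\delta$, $|h|\le\delta$ and $|v|\le\delta^2\kappa w_*$, where $\delta\le1$. Following Lemma \ref{rep}, we define
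\[
\Z(\sigma)=\mathbf E\Big[e^{t^2q^\sigma}\int dA\,F(A)\prod_x\sigma_x^{n_x}\sum_{\mathbf i,\mathbf j}\Theta\;[\tau]\D(\bT^\sigma,\bC^\sigma)\Big].
\]

\begin{lem}\label{stable}
For each $R\ge2$ there is $\delta>0$, independent of $N$, such that the following hold for $\delta$-small parameters and $\max_x|\sigma_x|\le R$.
\begin{enumerate}
\item If $\sigma=0$ outside $Y$, then the expression for $\Z(\sigma)$ converges absolutely and $|\Z(\sigma)|\le e^{3|Y|}$. It depends on $h,v$ only through their restrictions to the cells of $Y$, and it is holomorphic in $\sigma$, $s=t^2$, $h$ and $v$.
\item $\Z(0)=1$, and $\Z(\sigma+\sigma')=\Z(\sigma)\Z(\sigma')$ if the supports of $\sigma,\sigma'$ are disjoint and not adjacent.
\end{enumerate}
\end{lem}

\begin{proof}
By convexity, $|e^v-1|\le\delta^2(e^{\kappa w_*}-1)$. A graph has at least half as many edges as non-isolated vertices, so
\[
|F(A)|\le(2\delta)^{|A|}\prod_{\{a,b\}\subset A}e^{\kappa w_*(a,b)}.
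\]
By \eqref{gamma}, taking $|\tau_{x,l}|=C^{-1}e^{-Cm_x}$ ensures $\|J\|_1\le|A|$. Cauchy's estimate and Lemma \ref{detbound} then give
\[
\big|e^{t^2q^\sigma}[\tau]\D(\bT^\sigma,\bC^\sigma)\big|\le e^{|Y|+C_R\mu^2}\prod_{x\in Y}C_R^{n_x}e^{Cm_xn_x}.
\]
Only sets $A$ contained in the cells of $Y$ contribute. Using Lemmas \ref{pauli} and \ref{singular}, we find
\[
|\Z(\sigma)|\le\mathbf E\Big[e^{|Y|+C_R\mu^2}\prod_{x\in Y}\sum_{n\ge0}\frac{(C_R\delta)^n}{n!}\,e^{Cm_xn}\,2^{-n^2}\Big].
\]
Since $e^{Cm_xn}2^{-n^2}\le e^{C'm_x^2}$, this is at most
\[
e^{(1+C_R\delta)|Y|}\,\mathbf E\exp\Big(C_R\delta^2\sum_{x\in Y}M_x^2\Big).
\]
By \eqref{gauss}, the bound in (1) holds for small $\delta$. Holomorphy follows by dominated convergence, and $\Z$ is even in $t$ because $f$ and $-f$ have the same law.

For (2), let $Y,Y'$ be the two supports. A connected set $[x,y]\subset Y\cup Y'$ lies in one of them. So $\bT^{\sigma+\sigma'}$ and $\bC^{\sigma+\sigma'}$ are direct sums of operators acting over $\bigcup_{x\in Y}B_x$ and over $\bigcup_{x\in Y'}B_x$, and $q^{\sigma+\sigma'}=q^\sigma+q^{\sigma'}$. The quantities $F$, $\Theta$ and $dA$ factorize as well. The two resulting factors depend on $\db f$ in regions at distance greater than $5$, so they are independent.
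\end{proof}

Define
\[
\omega(Y)=\sum_{Y'\subset Y}(-1)^{|Y\setminus Y'|}\Z(1_{Y'}).
\]
This is the sum of the Taylor coefficients of $\Z$ over the monomials with support exactly $Y$. By Lemma \ref{stable} and Cauchy's estimate,
\begin{equation}\label{activity}
\Z(1)=\sum_Y\omega(Y),\qquad|\omega(Y)|\le\Big(\frac{e^3}{R-1}\Big)^{|Y|},
\end{equation}
and $\omega(Y)$ is the product of its values on the connected components of $Y$.

We use the theorem of Koteck\'y and Preiss \cite{KP} in the following form. For a graph of bounded degree and $b>0$, there is $\ep_0>0$, depending only on $b$ and the degree bound, with this property. If $\omega$ is multiplicative over components and $|\omega(Y)|\le\ep_0^{|Y|}$, then
\begin{equation}\label{KP}
\sum_Y\omega(Y)=\exp\sum_{X\text{ connected}}\Phi(X),\qquad|\Phi(X)|\le e^{-b|X|}.
\end{equation}
Here $\Phi(X)$ is a holomorphic function of $(\omega(Y))_{Y\subset X}$ which is determined by the graph induced on $X$.

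At most $C^n$ connected sets of size $n$ contain a given cell. We fix $b$ so large that
\begin{equation}\label{summable}
\sum_{X\ni x}|X|^ke^{-b|X|}\le C_k\qquad\text{for all }k .
\end{equation}
We then fix $R$ so that \eqref{activity} implies \eqref{KP}, and finally $\delta$ from Lemma \ref{stable}.

Now take $1+h=e^{su}(1+h')$ and $v=sw+v'$. These parameters are $\delta$-small if $|s|\le2\ep$, $|h'|\le\ep$ and $|v'|\le\ep w_*$, with $\ep$ small enough. The number $\Gamma(s)=\mathbf Ee^{s\V(\psi,\psi)/2}$ is finite, by $\V(\psi,\psi)\le4q$, Lemma \ref{detbound} and \eqref{gauss}. Since $\phi$ and $\psi$ are independent, Lemma \ref{rep}, \eqref{HS} and \eqref{split} give
\[
\Z(1)=\Gamma(s)e^{-sb_N}\,\E_2\Big[e^{sH_N}\prod_i(1+h'(a_i))\prod_{i<j}e^{v'(a_i,a_j)}\Big].
\]
The left side is nonzero by \eqref{KP}. Taking $h'=v'=0$ proves that $Z_N(2-s)\ne0$. Taking ratios, we get for $\beta=2-s$
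\begin{equation}\label{sources}
\E_\beta\Big[\prod_i(1+h'(a_i))\prod_{i<j}e^{v'(a_i,a_j)}\Big]=\exp\sum_X\big(\Phi(X;h',v')-\Phi(X;0,0)\big).
\end{equation}

\subsection{The mean energy}
Let $\rho_2$ be the two-point intensity under $\E_\beta$. By rotation invariance the one-point intensity is $1/\pi$. Put $\rho_2^T=\rho_2-\pi^{-2}$. By \eqref{energy}, $\E_\beta H_N=\frac12\iint G\rho_2^T$, and $\int G(a,b)\rho_2^T(a,b)\,db$ does not depend on $a$. The unit disc $\DD$ of the north chart has area $\pi/(1+\eta)$. Thus
\begin{equation}\label{meanenergy}
-\partial_\beta\log Z_N=\E_\beta H_N=\frac{N+1}2\,\mathcal E_N,\qquad\mathcal E_N:=\int_\DD\int_\Sp G\rho_2^T\,db\,da .
\end{equation}

We express $\mathcal E_N$ through derivatives of \eqref{sources}. For $b\in2\DD$ we use the source
\[
v_0(a,b)=G(a,b)\big(1_\DD(a)1_{2\DD}(b)+1_\DD(b)1_{2\DD}(a)\big),\qquad|v_0|\le Cw_* .
\]
For $|z|<1$ and $|z'|\ge2$ we have
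\[
G(z,z')=G(0,z')+\tfrac12\log\theta(z)+\sum_{j\ge1}\frac{(z/z')^j+(\bar z/\bar z')^j}{2j}=:\sum_lh_l(z)\tilde h_l(z'),
\]
where $h_l$ is supported in $\DD$, $\tilde h_l$ is supported outside $2\DD$, and there is one product for each term displayed. Define
\[
\Psi(X)=\partial_\lambda\Phi(X;0,\lambda v_0)\big|_{\lambda=0}+\sum_l\partial_\lambda\partial_{\lambda'}\Phi(X;\lambda h_l+\lambda'\tilde h_l,0)\big|_{\lambda=\lambda'=0}.
\]
Differentiating the logarithm of \eqref{sources}, we obtain
\begin{equation}\label{local}
\mathcal E_N=-\frac1{\pi^2}\int_\DD\int_{2\DD}G\,db\,da+\sum_X\Psi(X).
\end{equation}
The term $\Psi(X)$ vanishes unless a cell of $X$ meets $\DD$. In that case $X$ lies within distance $C|X|$ of the north pole, so $\sum_l\sup|h_l|\,\sup_X|\tilde h_l|\le C|X|$. Since $\Phi(X)$ only sees the sources on the cells of $X$, Cauchy's estimate gives
\begin{equation}\label{Psi}
|\Psi(X)|\le C|X|e^{-b|X|}.
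\end{equation}
By \eqref{summable}, $|\mathcal E_N|\le C$. This completes the proof of Theorem \ref{zero}.

\section{Proof of Theorem \ref{expansion}}

The formula \eqref{local} involves only the neighborhood of the north pole, where the size of the sphere enters through the parameter $\eta$. We will show that each term is holomorphic in this parameter.

\begin{lem}\label{curvature}
After decreasing $\ep$, the following holds. Let $X$ be a finite connected set of unit squares of the plane, one of which meets $\DD$, and put $r=100|X|$. There is a function $\Psi(X;\beta,\eta)$, holomorphic for $|\beta-2|<2\ep$ and $|\eta|<r^{-4}$, which satisfies \eqref{Psi} and such that $\Psi(X)=\Psi(X;\beta,1/N)$ for all $N>r^4$.
\end{lem}

\begin{proof}
The discs $B_x$, $x\in X$, and their unit neighborhoods lie in $|z|\le r$. For $N>r^4$, the cells in this region, their adjacency, the sets $[x,y]$, the functions $\varphi_{x,j}$ and the measure $dA$ do not depend on $N$. Also $\vartheta=1$ there. With $\ell=\chi_0*\chi_0*\log|\cdot|$, we therefore have
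\[
G_0(z,z')=-\ell(z-z')+\tfrac12\log\theta(z)+\tfrac12\log\theta(z').
\]
It follows that $w=\ell(z-z')-\log|z-z'|$ does not depend on $N$. Neither does the law of $\db f$ in this region, whose covariance is $\frac\pi4(\chi_0*\chi_0)(z-z')$.

The other ingredients of $\omega(Y)$, $Y\subset X$, are explicit functions of $\eta$. They are the kernels \eqref{kernels} with $N=1/\eta$, the kernel
\[
S^*(z,z')=\frac{1+\eta z\bar z'}{\bar z'-\bar z}\,P(z,z'),
\]
the multipliers $\xi=\theta\,\db f$ and $\xi^*=\theta\,\overline{\db f}$, the function
\[
u(z)=\tfrac12\ell(0)-\tfrac12\log\theta(z)-\frac1\pi\int w(z,z')\theta(z')^{-2}d^2z',
\]
and the sources $v_0,h_l,\tilde h_l$, which depend on $\eta$ only through $\log\theta$. We use these formulas as definitions for complex $|\eta|<r^{-4}$. They are holomorphic in $\eta$, including at $\eta=0$.

For $|z|,|z'|\le r$ we have $|\theta-1|\le r^{-2}$, and expanding the logarithms gives
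\[
P(z,z')=\frac1\pi\exp\Big(z\bar z'-\frac{|z|^2+|z'|^2}2+O(|\eta|r^4)\Big).
\]
The error term is bounded by an absolute constant. Moreover $P(z,z')/P(z,z_x)$ is still holomorphic in $z$, and $S^*$ is the adjoint of the operator $S$ with parameter $\bar\eta$. So the proof in Section \ref{prelim} gives (K1)--(K4) with absolute constants, where $\dd$ is now the distance in the plane. The functions $u$, $w$ and the sources obey the same bounds as before, up to absolute factors.

Section \ref{estimates} and Lemma \ref{stable} use only these bounds, the inequality \eqref{gauss} and the independence property of $\db f$. They never use \eqref{DS}, or the fact that $S^*$ and $\xi^*$ are the adjoints of $S$ and $\xi$. Hence $\omega(Y)$ is holomorphic in $\eta$ and satisfies the bound in \eqref{activity}, after decreasing $\delta$ and $\ep$ independently of $X$. Applying \eqref{KP} to the graph $X$ defines $\Phi(X)$, and the argument for \eqref{Psi} is unchanged.
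\end{proof}

Write $\Psi(X;\beta,\eta)=\sum_k\Psi_k(X;\beta)\eta^k$. By Cauchy's estimate,
\[
|\Psi_k(X;\beta)|\le C|X|\,r^{4k}e^{-b|X|}.
\]
For $N\ge2r^4$ we deduce
\[
\Big|\Psi(X)-\sum_{k<K}\Psi_k(X;\beta)N^{-k}\Big|\le C_K|X|^{4K+1}e^{-b|X|}N^{-K}.
\]
If $N<2r^4$, then $1<2r^4/N$. In this case the right side bounds each $\Psi_k(X;\beta)N^{-k}$ with $k<K$, and by \eqref{Psi} it also bounds $\Psi(X)$ for every set $X$ on the sphere of that size. The first term of \eqref{local} is holomorphic in $\eta$ near $0$. Summing over $X$ with \eqref{summable}, we obtain holomorphic functions $e_k$ such that
\[
\mathcal E_N=\sum_{k<K}e_k(\beta)N^{-k}+O_K(N^{-K})
\]
uniformly for $|\beta-2|<\ep$. By \eqref{meanenergy},
\begin{equation}\label{difference}
\log Z_N(\beta)-\log Z_N(2)=-\frac{N+1}2\sum_{k<K}N^{-k}\int_2^\beta e_k(\beta')\,d\beta'+O_K(N^{1-K}).
\end{equation}
This difference contains only integer powers of $N$, and no logarithm.

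It remains to recall the case $\beta=2$ \cite{Ca,JMP}. The monomials $z^j$ are orthogonal in $\mathcal L^0$, with squared norms $\pi N^j/\binom{N-1}j$. Hence
\[
Z_N(2)=e^{-\frac{N^2}2(\log N-1)}\,\pi^NN^{N(N-1)/2}\,\frac{\big(\prod_{j<N}j!\big)^2}{((N-1)!)^N}.
\]
The Stirling series for the Gamma function and the Barnes function give
\[
\log Z_N(2)=\frac N2\log(2\pi^3)-\frac16\log N+2\zeta'(-1)-\frac1{12}+\cdots,
\]
where the dots stand for a complete asymptotic series in negative integer powers of $N$. Adding this to \eqref{difference}, with $K$ replaced by $K+1$, proves Theorem \ref{expansion}. Since $Q_m(H_N)=(-\partial_\beta)^m\log Z_N$, Corollary \ref{series} follows by Cauchy's formula.

\section{Proof of Theorem \ref{clt}}

For $|\beta-2|<\ep/2$, the two statements on the cumulants follow from Cauchy's formula, applied to Theorem \ref{zero} and to \eqref{main}.

By \cite[Theorem 1.1]{Wu}, the variance of $\sum_{i\ne j}\log\dd(a_i,a_j)$ in the spherical ensemble is $(\log2-\pi^2/24)N+O(\log^2N)$. This sum is $-2H_N$ plus a constant, so
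\[
4p''(2)=\log2-\frac{\pi^2}{24}>0,
\]
in agreement with \cite{Ja}. By continuity, $p''\ge c$ on an interval $|\beta-2|<\ep'$. On this interval $cN\le\Var H_N\le CN$ for large $N$.

Let $\widehat H_N$ be the standardized energy. The bound on the cumulants gives
\[
\log\E_\beta e^{iy\widehat H_N}=-\frac{y^2}2+O\big(|y|^3N^{-1/2}\big),\qquad|y|\le c\sqrt N .
\]
After decreasing $c$, we get in this range
\[
\big|\E_\beta e^{iy\widehat H_N}-e^{-y^2/2}\big|\le CN^{-1/2}|y|^3e^{-y^2/4}.
\]
Esseen's smoothing inequality now bounds the Kolmogorov distance by $CN^{-1/2}$, which completes the proof of Theorem \ref{clt}.

\begin{thebibliography}{99}

\bibitem{AS} S. Armstrong and S. Serfaty. Local laws and rigidity for Coulomb gases at any temperature. \emph{Ann. Probab.}, 49:46--121, 2021.

\bibitem{BBNY} R. Bauerschmidt, P. Bourgade, M. Nikula and H.-T. Yau. The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem. \emph{Adv. Theor. Math. Phys.}, 23:841--1002, 2019.

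\bibitem{Bo} L. Bourgoin. Free energy of the Coulomb gas in the determinantal case on Riemann surfaces. arXiv:2508.20598, 2025.

\bibitem{BL} J. Boursier and T. Lebl\'e. Existence of a fluid phase for the two-dimensional one-component plasma. arXiv:2611.17174, 2026.

\bibitem{BF} D. Brydges and P. Federbush. Debye screening. \emph{Comm. Math. Phys.}, 73:197--246, 1980.

\bibitem{BMSS} A. Bufetov, S. Mkrtchyan, M. Shcherbina and A. Soshnikov. Entropy and the Shannon--McMillan--Breiman theorem for beta random matrix ensembles. arXiv:1301.0342, 2013.

\bibitem{BKS} S.-S. Byun, N.-G. Kang and S.-M. Seo. Partition functions of determinantal and Pfaffian Coulomb gases with radially symmetric potentials. \emph{Comm. Math. Phys.}, 401:1627--1663, 2023.

\bibitem{Ca} J.-M. Caillol. Exact results for a two-dimensional one-component plasma on a sphere. \emph{J. Physique Lett.}, 42:245--247, 1981.

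\bibitem{DL} L. D'Alimonte and P. Lammers. Free energy analyticity of the disordered XY model and Debye screening in the 2D Coulomb gas. arXiv:2603.28734, 2026.

\bibitem{FGY} R. Feng, F. G\"otze and D. Yao. Determinantal point processes on spheres: multivariate linear statistics. arXiv preprint, January 2023.

\bibitem{GJS} J. Glimm, A. Jaffe and T. Spencer. The particle structure of the weakly coupled $P(\varphi)_2$ model and other applications of high temperature expansions. In \emph{Constructive Quantum Field Theory}, Lecture Notes in Physics 25. Springer, 1973.

\bibitem{GS} I. C. Gohberg and E. I. Sigal. An operator generalization of the logarithmic residue theorem and the theorem of Rouch\'e. \emph{Math. USSR Sb.}, 13:603--625, 1971.

\bibitem{Im} J. Z. Imbrie. Debye screening for jellium and other Coulomb systems. \emph{Comm. Math. Phys.}, 87:515--565, 1983.

\bibitem{Ja} B. Jancovici. Exact results for the two-dimensional one-component plasma. \emph{Phys. Rev. Lett.}, 46:386--388, 1981.

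\bibitem{JMP} B. Jancovici, G. Manificat and C. Pisani. Coulomb systems seen as critical systems: finite-size effects in two dimensions. \emph{J. Stat. Phys.}, 76:307--329, 1994.

\bibitem{KMMW} S. Klevtsov, X. Ma, G. Marinescu and P. Wiegmann. Quantum Hall effect and Quillen metric. \emph{Comm. Math. Phys.}, 349:819--855, 2017.

\bibitem{KP} R. Koteck\'y and D. Preiss. Cluster expansion for abstract polymer models. \emph{Comm. Math. Phys.}, 103:491--498, 1986.

\bibitem{LS} T. Lebl\'e and S. Serfaty. Large deviation principle for empirical fields of Log and Riesz gases. \emph{Invent. Math.}, 210:645--757, 2017.

\bibitem{Le} M. Lewin. Coulomb and Riesz gases: the known and the unknown. \emph{J. Math. Phys.}, 63:061101, 2022.

\bibitem{Ma} I. G. Macdonald. \emph{Symmetric Functions and Hall Polynomials}, 2nd ed. Oxford University Press, 1995.

\bibitem{Qu} D. Quillen. Determinants of Cauchy--Riemann operators over a Riemann surface. \emph{Funct. Anal. Appl.}, 19:31--34, 1985.

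\bibitem{SM} R. R. Sari and D. Merlini. On the $\nu$-dimensional one-component classical plasma: the thermodynamic limit problem revisited. \emph{J. Stat. Phys.}, 14:91--100, 1976.

\bibitem{Se} E. Seiler. Schwinger functions for the Yukawa model in two dimensions with space-time cutoff. \emph{Comm. Math. Phys.}, 42:163--182, 1975.

\bibitem{Sf} S. Serfaty. Lectures on Coulomb and Riesz gases. arXiv:2407.21194, 2024.

\bibitem{Si} B. Simon. \emph{Trace Ideals and Their Applications}, 2nd ed. American Mathematical Society, 2005.

\bibitem{TF} G. T\'ellez and P. J. Forrester. Exact finite-size study of the 2D OCP at $\Gamma=4$ and $\Gamma=6$. \emph{J. Stat. Phys.}, 97:489--521, 1999.

\bibitem{Wu} H. Wu. Central limit theorem for energies of determinantal point processes on complex manifolds I. arXiv:2611.31229, 2026.

\bibitem{ZW} A. Zabrodin and P. Wiegmann. Large-$N$ expansion for the 2D Dyson gas. \emph{J. Phys. A}, 39:8933--8963, 2006.

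\end{thebibliography}
\end{document}
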